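\documentclass[a4paper,twoside,12pt]{article}

\usepackage{amsthm,amsmath,amsfonts,amssymb}
\usepackage{enumitem}
\usepackage[top=2.5cm,bottom=2.7cm,left=3cm,right=2.5cm]{geometry}

\swapnumbers
\theoremstyle{definition}
\newtheorem{defn}{Definition}[subsection]
\newtheorem{eg}[defn]{Example}
\theoremstyle{plain}
\newtheorem{thm}[defn]{Theorem}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{cor}[defn]{Corollary}
\numberwithin{equation}{section}
\setlist[enumerate]{font=\upshape}

\newcommand{\mcl}[1]{\mathcal{#1}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ip}[1]{\langle#1\rangle}
\newcommand{\vphi}{\varphi}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Bures Distance And The Round Complexity\\ Of Quantum Set Disjointness}
\author{Claude}
\date{Autonomous unpublished manuscript}
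\maketitle

\begin{abstract}
A. A. Razborov proved that two parties must exchange $\Omega(\sqrt n)$ qubits to decide whether two subsets of an $n$-element set meet. Later work left open the exact price of limiting or delaying their interaction. We determine it, starting from the description of Bures distance by contractive intertwiners. With at most $r$ messages the complexity is $\Theta(n/r+\sqrt n)$. If the parties are joined by a path with $d$ edges of bandwidth $b$, they need $\Omega(\sqrt{nd/b})$ rounds, whatever memory and entanglement the processors have. It follows that the quantum distributed complexity of computing the diameter of a network with $N$ vertices and diameter at most $D$ is $\sqrt{ND}$, up to logarithmic factors.
\end{abstract}

\section{Preliminaries}

\subsection{Introduction}

In the set disjointness problem Alice holds $x\in\{0,1\}^n$, Bob holds $y\in\{0,1\}^n$, and they must decide whether $x_i=y_i=1$ for some $i$. H. Buhrman, R. Cleve and A. Wigderson (\cite{BCW}) solved it with $O(\sqrt n\log n)$ qubits of communication. S. Aaronson and A. Ambainis (\cite{AA}) removed the logarithm, matching the lower bound of A. A. Razborov (\cite{Raz}). These protocols are highly interactive, and one would like to know how much of the saving survives when interaction is scarce.

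With $r\le\sqrt n$ messages, $O(n/r)$ qubits are enough. R. Jain, J. Radhakrishnan and P. Sen (\cite{JRS}) proved in 2003 that $\Omega(n/r^2)$ are needed. M. Braverman, A. Garg, Y. K. Ko, J. Mao and D. Touchette (\cite{BGKMT}) raised this to $\Omega(n/(r\log^8r))$, by an indirect argument resting on a strong direct product theorem. We prove the optimal bound $\Omega(n/r)$. More precisely, the lengths $q_1,\dots,q_r$ of the messages satisfy
\begin{equation*}
 \sqrt{q_1}+\dots+\sqrt{q_r}=\Omega(\sqrt n).
\end{equation*}
This contains Razborov's bound for disjointness, and the proof does not use it.

The gap has been wider when interaction is delayed. F. Le Gall and F. Magniez (\cite{LM}) showed that a quantum network with $N$ vertices and logarithmic bandwidth can compute its diameter $D$ in $\widetilde O(\sqrt{ND})$ rounds, where a tilde hides logarithmic factors. To show optimality they placed Alice and Bob at the ends of a path of length $d$. They obtained the lower bound $\widetilde\Omega(\sqrt{nd})$ for disjointness only when the intermediate processors have polylogarithmic memory. Without this assumption the best bounds known to us, for disjointness and for the diameter respectively, are
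\begin{equation*}
 \widetilde\Omega\big((nd^2)^{1/3}+\sqrt n\big)\qquad\text{and}\qquad\widetilde\Omega\big((ND^2)^{1/3}+\sqrt N\big).
\end{equation*}
They are due to F. Magniez and A. Nayak (\cite{MN}), who also exhibited a barrier to their method and raised the possibility of faster protocols. We show that $\sqrt{nd}$ and $\sqrt{ND}$ are the correct orders. For $D=\sqrt N$, for instance, the exponent in the lower bound goes from $2/3$ to the optimal $3/4$.

Our starting point is the treatment of Bures distance (\cite{Bures}) by B. V. R. Bhat and K. Sumesh (\cite{BS}). Building on D. Kretschmann, D. Schlingemann and R. F. Werner (\cite{KSW}), they fix representing vectors and compute the distance by varying a \emph{contractive} intertwiner. (See \cite{HMNW} for a use of such contractions in query lower bounds.) The cut-and-paste argument of \cite{JRS} uses instead the unitary intertwiners supplied by Uhlmann's theorem (\cite{Uhl}). At every message it pays for all the information exchanged so far. Contractions form a convex set, and we exploit this twice. First, by averaging solutions of least squares problems, we obtain an intertwiner which pays only for the information in the current message. Second, we average these intertwiners over the cuts of a network. The contributions of nested cuts add in squares, and this produces the factor $\sqrt d$.

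Several ingredients are borrowed. The least squares problems are a commutant form of H. Kosaki's variational formula for relative entropy (\cite{Kos}). Comparing their solutions is close to the resolvent method of D. Petz (\cite{Petz}), made quantitative by E. A. Carlen and A. Vershynina (\cite{CV}). The reduction to a single coordinate follows Z. Bar-Yossef, T. S. Jayram, R. Kumar and D. Sivakumar (\cite{BJKS}), with purifications handled as by D. Touchette (\cite{Tou}).

Section 2 constructs the intertwiner, and Section 3 derives one inequality valid for all protocols. In the last Section we apply it to two parties, to paths, to arbitrary networks and to the diameter.

\subsection{Bures distance and intertwiners}

Let $H$ be the Hilbert space of a finite set of qubits. Inner products are linear in the second variable. For a subset $A$ of the qubits, $A^c$ is its complement and $\mcl B_A$ is the algebra of operators on $H$ which act only on $A$. We identify these with operators on the Hilbert space of $A$. The reduced density matrix of a unit vector $\xi\in H$ on $A$ is denoted by $\xi_A$.

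Two unit vectors $\xi,\eta\in H$ represent the states $\xi_{A^c},\eta_{A^c}$ of $\mcl B_{A^c}$ in a common space. The intertwiners of this representation are the elements of $\mcl B_A$. Hence the formula of \cite[Proposition 2.2.4]{BS} for the Bures distance $\beta$ reads
\begin{equation}\label{bures}
 \beta(\xi_{A^c},\eta_{A^c})^2=\inf\big\{2-2\re\ip{\eta,T\xi}:T\in\mcl B_A,\ \norm T\le1\big\}.
\end{equation}

We write $S(\rho\|\sigma)=\tr\rho(\log\rho-\log\sigma)$ for relative entropy, with natural logarithms. It is finite exactly when the support of $\rho$ lies in that of $\sigma$. Mutual information is denoted by $I(R:K)$, and $I(R:C|K):=I(R:CK)-I(R:K)$. We need the following standard facts (see \cite{Wat}).
\begin{enumerate}
 \item[(a)] Relative entropy does not increase under partial traces.
 \item[(b)] $I(R_1\cdots R_k:C|K)=\sum_iI(R_i:C|KR_1\cdots R_{i-1})$.
 \item[(c)] If $C$ consists of $q$ qubits, then $I(R:C|K)\le2q\log2$.
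 \item[(d)] If $R$ is a uniform classical bit and $K$ is in the state $\omega_z$ when $R=z$, then $2I(R:K)=S(\omega_0\|\bar\omega)+S(\omega_1\|\bar\omega)$, where $\bar\omega=(\omega_0+\omega_1)/2$.
\end{enumerate}

\subsection{Quantum protocols}

Let $V$ be a finite set of processors, two of which are Alice and Bob.

\begin{defn}
A \emph{protocol} acts on finitely many \emph{working qubits}, each owned at any moment by one processor. They start in an arbitrary pure state independent of $x,y$. There follows a finite sequence of steps of two kinds.
\begin{enumerate}
 \item[(i)] In a \emph{local step} one processor applies a unitary to the qubits it owns. Alice's unitaries may depend on $x$ and Bob's on $y$. The others depend on neither.
 \item[(ii)] In a \emph{transfer} some qubits change owner. Their number is the \emph{size} of the transfer.
\end{enumerate}
Finally a designated output qubit is measured, and the protocol \emph{accepts} if the outcome is $1$. The ownership of the qubits at each moment is independent of $x,y$.
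\end{defn}

As usual, randomness, measurements and general local channels are included by purification. There is no restriction on memory or prior entanglement. The protocol \emph{solves disjointness} if it accepts intersecting inputs with probability at least $2/3$ and disjoint inputs with probability at most $1/3$.

If $V$ is the vertex set of a connected simple graph, a \emph{round of bandwidth $b$} consists of local steps, after which $b$ qubits cross each edge in each direction. The case $b=\Theta(\log\abs V)$ is the quantum CONGEST model.

\begin{defn}
A \emph{height} is a map $\vphi:V\to[0,1]$ with value $0$ at Alice and $1$ at Bob. A qubit has the height of its owner. For $h>0$, a transfer has \emph{reach} $h$ if the changes in height of its qubits all lie in $[0,h]$ (an \emph{upward} transfer) or all lie in $[-h,0]$ (a \emph{downward} transfer).
\end{defn}

Any transfer can be split into an upward and a downward one.

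\section{Bures distance: a canonical intertwiner}

Throughout this Section $\xi,\eta\in H$ are unit vectors. We select a nearly optimal contraction in (\ref{bures}) and study how it varies with $A$.

\subsection{Construction}

Given $A$, take Schmidt decompositions with respect to $A$ and $A^c$,
\begin{equation*}
 \xi=\sum_j\sqrt{\mu_j}\,u_j\otimes e_j,\qquad\eta=\sum_k\sqrt{\nu_k}\,v_k\otimes f_k,\qquad\mu_j,\nu_k>0.
\end{equation*}
Put $\rho=\xi_A$, $\sigma=\eta_A$ and
\begin{equation*}
 \tau=\tr_{A^c}|\eta\rangle\langle\xi|=\sum_{j,k}\sqrt{\mu_j\nu_k}\,\ip{e_j,f_k}\,|v_k\rangle\langle u_j|.
\end{equation*}

\begin{defn}
The \emph{canonical intertwiner} from $\xi$ to $\eta$ on $A$ is
\begin{equation*}
 \Phi_A=\Phi_A(\xi,\eta):=\int_0^\infty(\sigma+s)^{-1}\,\tau\,(\rho+s)^{-1}\,ds\ \in\ \mcl B_A .
\end{equation*}
\end{defn}

The integral converges because only nonzero eigenvalues occur in the expansion of $\tau$.

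\begin{prop}\label{basic}
The canonical intertwiner has the following properties.
\begin{enumerate}
 \item[(i)] $\norm{\Phi_A}\le1$.
 \item[(ii)] If $\eta=U\xi$ for a unitary $U\in\mcl B_A$, then $\Phi_A\xi=\eta$.
 \item[(iii)] If $W$ is a unitary in $\mcl B_A$ or in $\mcl B_{A^c}$, then $\Phi_A(W\xi,W\eta)=W\Phi_A(\xi,\eta)W^*$.
\end{enumerate}
\end{prop}

\begin{proof}
Note that $\int_0^\infty\rho(\rho+s)^{-2}ds$ is the support projection $P$ of $\rho$, and similarly for $\sigma$.

(i) For vectors $u,v$ in the Hilbert space of $A$, the number $\ip{v,\tau u}$ is the inner product of $(\langle u|\otimes1)\xi$ and $(\langle v|\otimes1)\eta$. So $\abs{\ip{v,\tau u}}^2\le\ip{v,\sigma v}\ip{u,\rho u}$. Apply this to $(\rho+s)^{-1}u$ and $(\sigma+s)^{-1}v$, and then use the Cauchy--Schwarz inequality in $s$:
\begin{equation*}
 \abs{\ip{v,\Phi_Au}}^2\le\int_0^\infty\ip{v,\sigma(\sigma+s)^{-2}v}\,ds\int_0^\infty\ip{u,\rho(\rho+s)^{-2}u}\,ds\le\norm v^2\norm u^2 .
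\end{equation*}

(ii) Here $\sigma=U\rho U^*$ and $\tau=U\rho$. Hence $\Phi_A=UP$, and $P\xi=\xi$.

(iii) In the first case $\rho,\sigma,\tau$ are all conjugated by $W$. In the second case they are unchanged and $W$ commutes with $\Phi_A$.
\end{proof}

\subsection{Intertwiners along a chain}

For $\lambda>0$ define a semi-inner product on the operators on $H$ by
\begin{equation*}
 \ip{c,a}_\lambda:=\ip{c\xi,a\xi}+\lambda\ip{a^*\eta,c^*\eta}.
\end{equation*}
It does not depend on $A$, and its seminorm satisfies $\norm{a\xi}\le\norm a_\lambda$. Set
\begin{equation*}
 a_A(\lambda):=\sum_{j,k}\frac{\sqrt{\mu_j\nu_k}\,\ip{e_j,f_k}}{\mu_j+\lambda\nu_k}\,|v_k\rangle\langle u_j|\in\mcl B_A,\qquad g_A(\lambda):=\norm{a_A(\lambda)}_\lambda^2,
\end{equation*}
and
\begin{equation*}
 \Delta(A):=S(\xi_{A^c}\|\eta_{A^c}).
\end{equation*}

\begin{lem}\label{resolvent}
For every set $A$ of qubits the following hold.
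\begin{enumerate}
 \item[(i)] $\ip{c,a_A(\lambda)}_\lambda=\ip{c\xi,\eta}$ for all $c\in\mcl B_A$.
 \item[(ii)] $\displaystyle\Phi_A=\int_0^\infty a_A(\lambda)\,\frac{d\lambda}{1+\lambda}$.
 \item[(iii)] If $\Delta(A)<\infty$, then $\displaystyle\Delta(A)=\int_0^\infty\Big(\frac1{1+\lambda}-g_A(\lambda)\Big)d\lambda$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The operator $a=a_A(\lambda)$ satisfies $a\rho+\lambda\sigma a=\tau$. Taking traces over $A$,
\begin{equation*}
 \ip{c,a}_\lambda=\tr\big(c^*(a\rho+\lambda\sigma a)\big)=\tr(c^*\tau)=\ip{c\xi,\eta}.
\end{equation*}

(ii) Compare the coefficients of $|v_k\rangle\langle u_j|$, using the substitution $s=\lambda\nu$ in
\begin{equation*}
 \int_0^\infty\frac{ds}{(\nu+s)(\mu+s)}=\int_0^\infty\frac{d\lambda}{(1+\lambda)(\mu+\lambda\nu)} .
\end{equation*}

(iii) Put $w_{jk}=\mu_j\abs{\ip{e_j,f_k}}^2$. Since $\Delta(A)$ is finite, each $e_j$ lies in the span of the $f_k$. Therefore $\sum w_{jk}=1$ and $\Delta(A)=\sum w_{jk}\log(\mu_j/\nu_k)$. By the proof of (i),
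\begin{equation*}
 g_A(\lambda)=\tr(a^*\tau)=\sum_{j,k}w_{jk}\,\frac{\nu_k}{\mu_j+\lambda\nu_k}.
\end{equation*}
The claim follows from the absolutely convergent integral
\begin{equation*}
 \int_0^\infty\Big(\frac1{1+\lambda}-\frac\nu{\mu+\lambda\nu}\Big)d\lambda=\log\frac\mu\nu.\qedhere
\end{equation*}
\end{proof}

The next Proposition shows that $\Phi_A$ attains the infimum in (\ref{bures}) up to a factor $2$. It explains our choice, though the later proofs do not depend on it.

\begin{prop}
If $\beta=\beta(\xi_{A^c},\eta_{A^c})$, then $\beta^2\le2-2\ip{\eta,\Phi_A\xi}\le2\beta^2$.
\end{prop}

\begin{proof}
By Lemma \ref{resolvent}, $\ip{\eta,\Phi_A\xi}=\int_0^\infty g_A(\lambda)(1+\lambda)^{-1}d\lambda$, which is real. The first inequality follows from (\ref{bures}). A contraction $T\in\mcl B_A$ has $\norm T_\lambda^2\le1+\lambda$, so expanding $\norm{a_A(\lambda)-T/(1+\lambda)}_\lambda^2\ge0$ gives
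\begin{equation*}
 (1+\lambda)g_A(\lambda)\ge2\re\ip{\eta,T\xi}-1.
\end{equation*}
Thus $g_A(\lambda)\ge(1-\beta^2)/(1+\lambda)$, and integration yields $\ip{\eta,\Phi_A\xi}\ge1-\beta^2$.
\end{proof}

We come to the estimate on which all the lower bounds rest.

\begin{thm}\label{chain}
Let $A_1^-\subseteq A_1^+\subseteq A_2^-\subseteq A_2^+\subseteq\dots\subseteq A_\ell^-\subseteq A_\ell^+$ be sets of qubits with $\Delta(A_1^-)<\infty$. Then
\begin{equation*}
 \Big\|\sum_{k=1}^\ell\big(\Phi_{A_k^+}-\Phi_{A_k^-}\big)\xi\Big\|^2\le\sum_{k=1}^\ell\big(\Delta(A_k^-)-\Delta(A_k^+)\big).
\end{equation*}
\end{thm}

\begin{proof}
All the entropies are finite by (a). Fix $\lambda$ and put $c_k(\lambda)=a_{A_k^+}(\lambda)-a_{A_k^-}(\lambda)\in\mcl B_{A_k^+}$. By Lemma \ref{resolvent}(i), $c_k(\lambda)$ is orthogonal to $\mcl B_{A_k^-}$ with respect to $\ip{\cdot,\cdot}_\lambda$. This algebra contains $a_{A_k^-}(\lambda)$ and $c_1(\lambda),\dots,c_{k-1}(\lambda)$. Using Pythagoras' theorem twice,
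\begin{equation*}
 \Big\|\sum_kc_k(\lambda)\xi\Big\|^2\le\Big\|\sum_kc_k(\lambda)\Big\|_\lambda^2=\sum_k\norm{c_k(\lambda)}_\lambda^2=\sum_k\big(g_{A_k^+}(\lambda)-g_{A_k^-}(\lambda)\big).
\end{equation*}
Call the last sum $G(\lambda)$. Since $\int_0^\infty(1+\lambda)^{-2}d\lambda=1$, Lemma \ref{resolvent}(ii) and the Cauchy--Schwarz inequality give
\begin{equation*}
 \Big\|\sum_k\big(\Phi_{A_k^+}-\Phi_{A_k^-}\big)\xi\Big\|\le\int_0^\infty\sqrt{G(\lambda)}\,\frac{d\lambda}{1+\lambda}\le\Big(\int_0^\infty G(\lambda)\,d\lambda\Big)^{\frac12}.
\end{equation*}
By Lemma \ref{resolvent}(iii) the last integral equals $\sum_k(\Delta(A_k^-)-\Delta(A_k^+))$.
\end{proof}

\section{Bures distance: protocols}

In this Section we fix a protocol with inputs in $\{0,1\}^n$.

\subsection{Reduction to one coordinate}

We run the protocol on superpositions of inputs. The inputs are stored in \emph{auxiliary qubits}, which control the unitaries of Alice and Bob. Auxiliary qubits are never transferred and are never acted upon except as controls.

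For $J\subseteq\{1,\dots,n\}$, \emph{experiment $J$} is as follows. For each $j$ take auxiliary qubits $Z_j,R_j$ in the state $(|00\rangle+|11\rangle)/\sqrt2$. If $j\in J$, then Alice owns $Z_j$ and uses it as $x_j$, while $y_j=0$. If $j\notin J$, then Bob owns $Z_j$ and uses it as $y_j$, while $x_j=0$.

For $1\le i\le n$, \emph{experiment $(J,i)$} is obtained by deleting $Z_i,R_i$ and giving Alice and Bob auxiliary qubits $X$ and $Y$, used as $x_i$ and $y_i$. In this experiment $R_j$ belongs to the owner of $Z_j$ if $j>i$, and to nobody if $j<i$. For given $i$ it depends only on $J\setminus\{i\}$.

Let $|+\rangle=(|0\rangle+|1\rangle)/\sqrt2$. At any moment of experiment $(J,i)$, denote by
\begin{equation*}
 \xi,\qquad\eta,\qquad\tilde\eta,\qquad\zeta
\end{equation*}
the state vectors obtained when $XY$ starts in $|0\rangle|0\rangle$, $|+\rangle|0\rangle$, $|0\rangle|+\rangle$, $|+\rangle|+\rangle$ respectively.

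A \emph{left region} consists of Alice's auxiliary qubits and a set of working qubits, the latter being the same for all $(J,i)$. For left regions, $\Phi_A$ and $\Delta(A)$ refer to the pair $(\xi,\eta)$. \emph{Right regions} are defined with Bob in place of Alice, and for them we use the pair $(\xi,\tilde\eta)$. The symbol $\E$ denotes the average over independent uniform $J$ and $i$.

\begin{lem}\label{direct}
Let $A^-\subseteq A^+$ be two left regions, or two right regions, which differ by $q$ qubits. Then at any moment $\Delta(A^-)$ and $\Delta(A^+)$ are finite, and
\begin{equation*}
 \E\big(\Delta(A^-)-\Delta(A^+)\big)\le\frac{6q}n .
\end{equation*}
\end{lem}

\begin{proof}
By symmetry we consider left regions. Let $\xi'$ be the state vector obtained when $XY$ starts in $|1\rangle|0\rangle$. Then $\eta=(\xi+\xi')/\sqrt2$, and $X$ has value $0$ in $\xi$ and $1$ in $\xi'$. So on any set of qubits not containing $X$, the reduced state of $\eta$ is the mean of those of $\xi$ and $\xi'$. This proves finiteness.

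Put $C=A^+\setminus A^-$ and fix $J$. Let $O$ consist of the working qubits outside $A^+$ and of all $Z_j,R_j$ with $j\notin J$. For $i\in J$ set
\begin{equation*}
 K_i=O\cup\{R_j:j\in J,\ j<i\}.
\end{equation*}
In experiment $(J,i)$ the complements of $A^+$ and $A^-$ are $K_iY$ and $CK_iY$. The qubit $Y$ is in the state $|0\rangle$ in $\xi,\xi',\eta$, and may be ignored.

Now consider experiment $J$ at the same moment. After $Z_i$ is traced out, $R_i$ is a uniform classical bit, and the conditional states of $CK_i$ are the reduced states of $\xi$ and $\xi'$. By (d),
\begin{align*}
 2I(R_i:C|K_i)={}&\big[S(\xi_{CK_i}\|\eta_{CK_i})-S(\xi_{K_i}\|\eta_{K_i})\big]\\
 &+\big[S(\xi'_{CK_i}\|\eta_{CK_i})-S(\xi'_{K_i}\|\eta_{K_i})\big].
\end{align*}
The second bracket is nonnegative by (a). The first is the value $\delta(J,i)$ of $\Delta(A^-)-\Delta(A^+)$ in experiment $(J,i)$. Hence (b) and (c) give
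\begin{equation*}
 \sum_{i\in J}\delta(J,i)\le2I\big((R_j)_{j\in J}:C\,|\,O\big)\le4q\log2 .
\end{equation*}
Finally, $\delta(J,i)$ does not depend on whether $i\in J$, an event of probability $1/2$. Therefore $\E\,\delta=2\,\E(1_{i\in J}\,\delta)\le(8q\log2)/n\le6q/n$.
\end{proof}

\subsection{The main inequality}

The vectors $\xi,\eta,\tilde\eta$ involve only disjoint inputs. Using intertwiners we build from them an approximation to $\zeta$, which has a component on intersecting inputs.

\begin{thm}\label{main}
Suppose a protocol accepts all disjoint inputs with probability at most $p_0$, and all inputs with exactly one common element with probability at least $p_1$. Suppose that, for some height, the $m$-th transfer has size at most $q_m$ and reach $h_m$. Then
\begin{equation*}
 \frac12\sqrt{p_1}-\sqrt{p_0}\le\frac1{\sqrt n}\Big(3+10\sum_mh_m\sqrt{q_m}\Big).
\end{equation*}
\end{thm}

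\begin{proof}
Work in experiment $(J,i)$. For $0\le\theta<\frac12$ let $A_\theta$ be the set of qubits currently owned by processors of height at most $\theta$, and $B_\theta$ the set owned by processors of height at least $1-\theta$. These are left and right regions respectively, and every $A_\theta$ is disjoint from every $B_{\theta'}$. Define
\begin{equation*}
 \Phi:=2\int_0^{1/2}\Phi_{A_\theta}(\xi,\eta)\,d\theta,\qquad\Psi:=2\int_0^{1/2}\Phi_{B_\theta}(\xi,\tilde\eta)\,d\theta .
\end{equation*}
The integrands are step functions. By Proposition \ref{basic}(i), $\Phi$ and $\Psi$ are contractions, and they act on disjoint sets of qubits. We follow
\begin{equation*}
 \varepsilon:=\norm{\zeta-\Phi\Psi\xi}
\end{equation*}
through the protocol.

\emph{Start:} Let $U_X,U_Y$ be the Hadamard gates on $X,Y$. Initially $\eta=U_X\xi$, $\tilde\eta=U_Y\xi$ and $\zeta=U_XU_Y\xi$. By Proposition \ref{basic}(ii), $\Phi\Psi\xi=\Phi U_Y\xi=U_Y\Phi\xi=\zeta$. So $\varepsilon=0$.

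\emph{Local steps:} All four vectors are multiplied by the same unitary $W$, which acts on the qubits of one processor. Each region contains all of these qubits or none of them. By Proposition \ref{basic}(iii), $\Phi$ and $\Psi$ are conjugated by $W$. So $\varepsilon$ is unchanged.

\emph{Transfers:} Consider an upward transfer of size at most $q$ and reach $h$; the downward case is symmetric. The vectors stay fixed. Marking the new regions and operators with a prime, we have
\begin{equation}\label{nested}
 A'_\theta\subseteq A_\theta\subseteq A'_{\theta+h},\qquad B_\theta\subseteq B'_\theta\subseteq B_{\theta+h},
\end{equation}
each inclusion holding whenever its subscripts lie in $[0,\frac12)$. In particular $\Psi$ commutes with both $\Phi$ and $\Phi'$. Thus
\begin{equation*}
 \Phi'\Psi'\xi-\Phi\Psi\xi=\Phi'(\Psi'-\Psi)\xi+\Psi(\Phi'-\Phi)\xi,
\end{equation*}
and hence
\begin{equation}\label{step}
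 \varepsilon'\le\varepsilon+\norm{(\Psi'-\Psi)\xi}+\norm{(\Phi-\Phi')\xi}.
\end{equation}
Write
\begin{equation*}
 \Phi-\Phi'=2\int_0^h\sum_k\big(\Phi_{A_{\theta+kh}}-\Phi_{A'_{\theta+kh}}\big)\,d\theta,
\end{equation*}
where $k$ runs over the integers $k\ge0$ with $\theta+kh<\frac12$. For fixed $\theta$, the sets in this sum form a chain as in Theorem \ref{chain}, by (\ref{nested}). The differences $A_{\theta+kh}\setminus A'_{\theta+kh}$ are then pairwise disjoint. They consist of transferred qubits, so their sizes add up to at most $q$. Theorem \ref{chain} and Lemma \ref{direct} give
\begin{equation*}
 \E\Big\|\sum_k\big(\Phi_{A_{\theta+kh}}-\Phi_{A'_{\theta+kh}}\big)\xi\Big\|^2\le\frac{6q}n .
\end{equation*}
Consequently $\E\norm{(\Phi-\Phi')\xi}\le2h\sqrt{6q/n}$. The second chain in (\ref{nested}) gives the same bound for $\Psi'-\Psi$. By (\ref{step}), $\E\,\varepsilon$ grows by at most $4h\sqrt{6q/n}\le10h\sqrt{q/n}$.

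\emph{Output:} After the last step remove the output qubit from every region which contains it, and redefine $\Phi,\Psi$ accordingly. At most one of the two families of regions is affected, and each of its members loses at most one qubit. The inequality (\ref{step}) still holds. Applying Theorem \ref{chain} with $\ell=1$ and Lemma \ref{direct} for each $\theta$, we see that $\E\,\varepsilon$ grows by at most $\sqrt{6/n}$. Altogether,
\begin{equation}\label{total}
 \E\,\varepsilon\le\frac1{\sqrt n}\Big(3+10\sum_mh_m\sqrt{q_m}\Big).
\end{equation}

Let $\Pi$ be the projection onto the value $1$ of the output qubit. It now commutes with $\Phi$ and $\Psi$. All inputs occurring in $\xi$ are disjoint, so
\begin{equation*}
 \norm{\Pi\Phi\Psi\xi}\le\norm{\Pi\xi}\le\sqrt{p_0}.
\end{equation*}
In $\zeta$ the event $X=Y=1$ has probability $1/4$, and on it the inputs have exactly one common element. So $\norm{\Pi\zeta}\ge\frac12\sqrt{p_1}$. Therefore $\varepsilon\ge\frac12\sqrt{p_1}-\sqrt{p_0}$ for every $(J,i)$, and (\ref{total}) gives the result.
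\end{proof}

\begin{cor}\label{cost}
There is an absolute constant $c>0$ such that every protocol solving disjointness with $n\ge3600$ satisfies
\begin{equation*}
 \sum_mh_m\sqrt{q_m}\ge c\sqrt n,
\end{equation*}
with $h_m,q_m$ as in Theorem \ref{main}.
\end{cor}

\begin{proof}
Run a fixed number of copies in parallel and take the majority, so that the error is at most $1/10$. This multiplies every $q_m$ by a constant and leaves $h_m$ unchanged. Now apply Theorem \ref{main}, noting that $\frac12\sqrt{0.9}-\sqrt{0.1}-3/\sqrt n>0.1$.
\end{proof}

\section{Round complexity of disjointness and diameter}

It remains to choose heights. All the lower bounds below allow arbitrary prior entanglement, and the matching protocols use none.

\subsection{Two parties}

\begin{thm}\label{two}
If Alice and Bob solve disjointness with messages of $q_1,\dots,q_r$ qubits and $n\ge3600$, then $\sum_m\sqrt{q_m}\ge c\sqrt n$. The quantum communication complexity of disjointness with at most $r$ messages is
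\begin{equation*}
 \Theta\Big(\frac nr+\sqrt n\Big),
\end{equation*}
uniformly in $r\ge1$.
\end{thm}

\begin{proof}
Each message is a transfer of reach $1$, so the first claim is Corollary \ref{cost}. Let $Q=\sum q_m$. Then $\sum\sqrt{q_m}\le\sqrt{rQ}$, and also $\sum\sqrt{q_m}\le Q$ since the $q_m$ are integers. Hence $Q\ge\max\{c^2n/r,\,c\sqrt n\}$.

The upper bound is known (see \cite{JRS}). The protocol of \cite{AA} handles inputs of length $k$ with $O(\sqrt k)$ qubits, hence $O(\sqrt k)$ messages. Its error is one-sided once the common element it finds is verified. Run it in parallel on blocks of length a small multiple of $\min\{r^2,n\}$, and accept if it accepts on some block. For bounded $r$, Alice simply sends $x$.
\end{proof}

\subsection{Paths and general networks}

\begin{thm}\label{line}
Let Alice and Bob be the ends of a path with $d$ edges, and let $n\ge3600$. Every protocol which solves disjointness needs at least $\frac c2\sqrt{nd/b}$ rounds of bandwidth $b$.
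\end{thm}

\begin{proof}
Give height $k/d$ to the vertex at distance $k$ from Alice. A round consists of an upward and a downward transfer, each of size $bd$ and reach $1/d$. It contributes $2\sqrt{b/d}$ to the sum in Corollary \ref{cost}.
\end{proof}

\begin{eg}
The known protocol based on Grover search (see \cite{LM,MN}) shows that Theorem \ref{line} is sharp up to a constant whenever $\log_2n\le bd\le n$. Divide the coordinates into blocks of length at most $bd$. Alice searches for a block containing a common element, using $O(\sqrt{n/(bd)})$ queries. For a query she sends, in superposition, the number of a block and her bits in it. Bob applies the appropriate sign and returns the qubits, and Alice uncomputes her bits. These $O(bd)$ qubits can be pipelined along the path in $O(d)$ rounds. The total is $O(\sqrt{nd/b})$ rounds.
\end{eg}

For a general graph with edge set $E$, the role of $d$ is played by the \emph{effective resistance} $R$ between Alice and Bob, given by
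\begin{equation*}
 \frac1R=\min_\vphi\sum_{\{u,v\}\in E}\big(\vphi(u)-\vphi(v)\big)^2,
\end{equation*}
the minimum being over all heights. We do not claim that the following bound is sharp for every graph.

\begin{prop}
On a connected graph with $N$ vertices, disjointness with $n\ge3600$ needs $\Omega\big(\sqrt{nR/(b\log N)}\big)$ rounds of bandwidth $b$.
\end{prop}

\begin{proof}
Take a minimizing height. The Cauchy--Schwarz inequality along a path from Alice to Bob shows that $R\le N$. Let $L=\lceil\frac32\log_2N\rceil$. For $0\le j<L$ let $E_j$ be the set of edges whose ends differ in height by an amount in $(2^{-j-1},2^{-j}]$, and let $E_L$ contain the remaining edges. Then
\begin{equation*}
 \sum_{j=0}^L4^{-j}\abs{E_j}\le\frac4R+\frac{N^2}{N^3}\le\frac5R .
\end{equation*}
In a round, the qubits crossing $E_j$ form an upward and a downward transfer, each of size $b\abs{E_j}$ and reach $2^{-j}$. (Edges whose ends have equal height are oriented arbitrarily.) So a round contributes
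\begin{equation*}
 2\sum_{j=0}^L2^{-j}\sqrt{b\abs{E_j}}\le2\sqrt{5(L+1)b/R}
\end{equation*}
to the sum in Corollary \ref{cost}.
\end{proof}

\subsection{The diameter}

Here the input is the graph itself, on a fixed set of $N$ vertices. Each vertex knows its neighbours, and a designated vertex must give the answer with error at most $1/3$. Prior entanglement is independent of the edges. The reduction below is a variant of the one in \cite{LM}, which stretches a gadget of A. Abboud, K. Censor-Hillel and S. Khoury (\cite{ACK}).

\begin{thm}\label{diam}
Let $N\ge14400$ and $3\le D\le N/(4\log_2N)$. Every quantum distributed algorithm which distinguishes diameter $D$ from diameter $D+1$ on graphs with $N$ vertices needs
\begin{equation*}
 \Omega\Big(\sqrt{\frac{ND}{b\log N}}\Big)
\end{equation*}
rounds of bandwidth $b$.
\end{thm}

\begin{proof}
Put $n=\lfloor N/4\rfloor$, $m=\lceil\log_2n\rceil$ and $d=D-2$. Label the coordinates $1,\dots,n$ by distinct strings of $m$ bits. Take $2m+2$ disjoint paths with $d$ edges, called tracks. Join their left ends into a clique, and likewise their right ends. Add vertices $u_1,\dots,u_n$, attached to left ends, and $v_1,\dots,v_n$, attached to right ends, as follows.
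\begin{enumerate}
 \item[(i)] There is a track for each $(k,z)\in\{1,\dots,m\}\times\{0,1\}$. Attach $u_i$ to it if the $k$-th bit of $i$ is $z$, and attach $v_i$ to it otherwise.
 \item[(ii)] To the next track attach every $v_i$, and those $u_i$ with $x_i=0$.
 \item[(iii)] To the last track attach every $u_i$, and those $v_i$ with $y_i=0$.
\end{enumerate}
Since $2m+2\le2\log_2N$, we have used at most $N$ vertices. Attach each remaining vertex to all the left ends.

The distance from $u_i$ to $v_j$ is $d+2$ if they are attached to a common track, and $d+3$ otherwise. The second case occurs exactly when $i=j$ and $x_i=y_i=1$. All other distances are at most $d+2$. Indeed, any two vertices of the tracks lie on a cycle of length $2d+2$. An attached vertex reaches all the ends on its side in two steps. Two attached vertices on the same side have a common neighbour. Each of the remaining vertices shares a track with every $v_j$. Thus the diameter is $D$ if the inputs are disjoint, and $D+1$ if they are not.

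An algorithm on this graph can be simulated, round for round, on a path with $d$ edges and bandwidth $(2m+2)b$. For $0\le k\le d$, the $k$-th processor simulates the $k$-th vertices of all the tracks. Alice also simulates the vertices attached on the left, and Bob those attached on the right. The edges depending on $x$ are internal to Alice, and those depending on $y$ are internal to Bob. The simulation solves disjointness, so Theorem \ref{line} gives the bound, since $d\ge D/3$.
\end{proof}

\begin{cor}
For $4\le D<N$, the worst-case round complexity of computing the diameter in the quantum CONGEST model, over graphs with $N$ vertices and diameter at most $D$, is $\widetilde\Theta(\sqrt{ND})$.
\end{cor}

\begin{proof}
The upper bound $\widetilde O(\sqrt{ND})$ is the main theorem of \cite{LM}. For the lower bound apply Theorem \ref{diam} with $b=\Theta(\log N)$ and with $\min\{D-1,\lfloor N/(4\log_2N)\rfloor\}$ in place of $D$. This minimum is $\Omega(D/\log N)$.
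\end{proof}

\end{document}
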